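\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{defi}{Definition}[section]
\newtheorem{theo}[defi]{Theorem}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{coro}[defi]{Corollary}
\newtheorem{ques}[defi]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\varphi}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}

\title[Non-discrete groups of diffeomorphisms]{Differentiable conjugacy for non-discrete groups of diffeomorphisms in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a minimal group of diffeomorphisms of a closed manifold that has a sink, preserves no foliation and is locally non-discrete. We prove that every homeomorphism conjugating it to a group of diffeomorphisms is smooth. This applies to every dense subgroup of $\Diff_0(M)$. The result extends to pseudogroups, hence to foliations of any codimension, and the only exceptions are then affine.
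\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A theorem of Takens \cite{Takens}, extended by Filipkiewicz \cite{Fil}, says that a homeomorphism $h:M\to M'$ conjugating $\Diff(M)$ to $\Diff(M')$ is a diffeomorphism. If $\Diff(M)$ is replaced with a countable subgroup, the conclusion often fails. Monclair \cite{Monclair} points out that a general criterion is lacking even for circle actions that are topologically conjugate into $\PSL(2,\R)$. The classical theorems of Herman \cite{Herman} and Ghys \cite{Ghys} concern Diophantine rotations and surface groups, and the criterion of \cite{Monclair} asks the action under study to preserve an area form on pairs of points.

The purpose of this paper is to give a criterion that holds in every dimension and involves only one of the two actions. Its terms are defined below.

\begin{theo}\label{closed}
Let $M$ be a closed connected manifold, and let $\Gamma\subset\Diff(M)$ be a minimal and primitive group with a sink. If $\Gamma$ is locally non-discrete, then every homeomorphism $h:M\to M'$ such that $h\Gamma h^{-1}\subset\Diff(M')$ is a diffeomorphism.
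\end{theo}

The group need not be analytic or finitely generated, and there is no pinching or non-resonance condition on the sink. Nothing is assumed about $h$ beyond continuity, nor about $h\Gamma h^{-1}$ beyond the smoothness of its elements.

\subsection{Pseudogroups and rigidity}

Manifolds have positive dimension. Smooth means $C^\infty$, diffeomorphisms and vector fields are smooth, and convergence of maps is $C^\infty$ convergence on compact sets. A \textbf{pseudogroup} $\G$ on a manifold $M$ of dimension $n$ is a set of diffeomorphisms between open subsets of $M$ that contains the identity and is stable under restriction, inversion and composition. A group is identified with the pseudogroup of restrictions of its elements.

We call $\G$ \textbf{minimal} if all its orbits are dense, \textbf{primitive} if it preserves no smooth foliation of dimension strictly between $0$ and $n$, and \textbf{affine} if it preserves a flat torsion free connection. A \textbf{sink} is a pair $(a,p)$ with $a\in\G$ and $a(p)=p$, such that all eigenvalues of $Da(p)$ have modulus less than $1$. A map is \textbf{flat} at $x$ if it fixes $x$ and has the same Taylor series there as the identity.

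\begin{defi}
A pseudogroup $\G$ is \textbf{locally non-discrete} if there are a non-empty open set $U$ and elements $g_k\in\G$, defined on $U$ and flat at no point of $U$, that converge to the identity on $U$.

It is \textbf{rigid} if every homeomorphism $h:M\to M'$ onto a smooth manifold, such that $hgh^{-1}$ is smooth for all $g\in\G$, is a diffeomorphism.
\end{defi}

For analytic maps on a connected set $U$, the flatness condition just says that $g_k\neq\Id$. Thus Theorem \ref{closed} covers analytic groups that are not discrete in $\Diff(M)$. Free groups generated by analytic diffeomorphisms close to the identity are non-discrete by \cite{Ghys2}.

Theorem \ref{closed} is a consequence of the following local statement, which is our main result.

\begin{theo}\label{main}
Let $\G$ be a minimal, primitive and locally non-discrete pseudogroup with a sink. If $\G$ is not affine, then it is rigid.
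\end{theo}

The affine exception does occur (Section \ref{sec:examples}). If both $\G$ and $h\G h^{-1}$ are analytic, then so is $h$ (Proposition \ref{analytic}).

Results of this kind go back to Shcherbakov \cite{Sh} and Nakai \cite{Nakai}, for non-solvable groups of holomorphic germs in one variable. For analytic circle diffeomorphisms they are due to Rebelo \cite{Rebelo} and to Eskif and Rebelo \cite{ER}. The latter treat conjugacies between two locally non-discrete groups, and under further hypotheses they transfer non-discreteness from one group to the other. In higher dimension, Loray and Rebelo \cite{LR} studied holomorphic pseudogroups containing a contraction with pinched eigenvalues. Belliart \cite{Belliart} found, on every closed analytic manifold, an open set of analytic actions of the free group such that any conjugacy between two of them is analytic.

The method of these works is to find local flows in the closures of \emph{both} actions and to match them. In Theorem \ref{main}, we only know that the maps $hg_kh^{-1}$ tend to the identity uniformly. Most of the proof consists in finding other elements for which derivatives are controlled on both sides.

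\subsection{Dense subgroups}

A continuous action of a Lie group by diffeomorphisms is smooth \cite{MZ}. Like the theorem of Takens, this uses the smoothness of all elements of the group. In the following cases a dense subgroup is enough.

\begin{coro}\label{dense}
Let $M$ be closed and connected, and let $G\subset\Diff(M)$ be one of the following groups:
\begin{itemize}
\item the identity component $\Diff_0(M)$;
\item the identity component of the group of contactomorphisms of a contact structure on $M$;
\item a connected non-compact simple Lie group, acting on $M=G/P$ where $P$ is a maximal parabolic subgroup.
\end{itemize}
Then every subgroup of $\Diff(M)$ whose closure contains $G$ is rigid.
\end{coro}

In particular, any dense subgroup of $\Diff_0(M)$ determines the smooth structure of $M$. In the terminology of \cite{Monclair}, a smooth circle action that is topologically conjugate to a dense subgroup of $\PSL(2,\R)$ is differentially Fuchsian, hence area-preserving.

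\subsection{Foliations}

A homeomorphism between two foliations induces a topological conjugacy between their holonomy pseudogroups on suitable transversals. Theorem \ref{main} therefore has the following translation.

\begin{coro}
Let $\mathcal F$ be a smooth foliation of any codimension that is not transversely affine. Assume that its holonomy pseudogroup is minimal, primitive, locally non-discrete and has a sink. Then every homeomorphism sending $\mathcal F$ to a smooth foliation is transversely a diffeomorphism.
\end{coro}

\subsection{Flows and sinks}

Two steps of the proof can be stated separately. We call a vector field \textbf{adherent} to $\G$ if every point of its domain has a neighbourhood on which the time $t$ map of its flow is a limit of elements of $\G$, for all small $|t|$.

\begin{theo}\label{flows}
Let $\G$ be a minimal, primitive and locally non-discrete pseudogroup with a sink. Then adherent vector fields span every tangent space.
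\end{theo}

The image of a sink under a topological conjugacy is attracting, but it may have eigenvalues of modulus $1$. For this reason the existence of a sink for the second action is a hypothesis in the work of Gorodnik and Spatzier \cite{GS} on higher rank lattices. For conjugacies of minimal actions, it always holds.

\begin{theo}\label{sinks}
Let $\G$ be a minimal pseudogroup with a sink, and let $h$ be a homeomorphism such that $hgh^{-1}$ is smooth for all $g\in\G$. Then $\G$ has a sink $(a,p)$ such that $(hah^{-1},h(p))$ is also a sink.
\end{theo}

Our results say nothing about discrete boundary actions, nor about the exceptional minimal sets of \cite{Monclair}. They also leave out conservative groups, which have no sinks.

\begin{ques}
Is every dense subgroup of the group of volume preserving, or Hamiltonian, diffeomorphisms of a closed connected manifold of dimension at least $2$ rigid?
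\end{ques}

\subsection{Structure of the paper}

Theorems \ref{flows} and \ref{sinks} are proved in Sections \ref{sec:flows} and \ref{sec:sinks}. In Section \ref{sec:count}, we find families of words in $\G$ whose number grows at an arbitrarily large exponential rate, while their derivatives grow at a fixed rate. This is the step that fails for affine pseudogroups. In Section \ref{sec:returns}, we show that the bound on derivatives passes to $h\G h^{-1}$. The pigeonhole principle then gives elements that are very close to the identity, near one point, for both actions at once. In Section \ref{sec:rigid}, we turn them into flows matched by $h$ and conclude. Section \ref{sec:examples} discusses the hypotheses.

\section{Vector fields in the closure}\label{sec:flows}

\subsection{Adherent vector fields}

We write $\p_X^t$ for the local flow of $X$. A diffeomorphism is a \textbf{limit} on an open set $U$ if it is the limit of a sequence of elements of $\G$ defined on $U$. On slightly smaller domains, inverses and compositions of limits are limits. Their germs form a groupoid $\overline\G$, which preserves the family of adherent vector fields.

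\begin{lemma}\label{euler}
Let $f_k$ be limits on an open subset $U$ of a chart, and let $\e_k>0$ tend to $0$. Assume that $(f_k-\Id)/\e_k$ converges to a vector field $X$. Then near each point of $U$ we have $f_k^{\lfloor t/\e_k\rfloor}\to\p_X^t$ for all small $t\ge0$, and $X$ is adherent.
\end{lemma}

\begin{proof}
Write $f_k=\Id+\e_kX_k$. Composition with $f_k$ acts on $r$-jets of maps by $\Id+\e_kX_k^{(r)}$, where the prolongation $X^{(r)}_k$ converges to $X^{(r)}$. The convergence of Euler's method for these vector fields gives $C^r$ convergence for every $r$. Negative times are obtained by taking inverses.
\end{proof}

Applying this to $\p_X^{1/k}\circ\p_Y^{1/k}$, we see that the germs at $x$ of adherent vector fields form a vector space $\g_x$.

We will often use minimality in the following form: a non-empty invariant open set is equal to $M$. Hence an invariant lower semicontinuous function is constant.

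\begin{lemma}\label{span}
Let $\G$ be minimal and primitive. Let $\mathcal A$ be a family of locally defined vector fields, not all zero, that is invariant under $\G$ and under the local flows of its members. Then $\mathcal A$ spans every tangent space.
\end{lemma}

\begin{proof}
Let $D_x\subset T_xM$ be the span. Its dimension is invariant and lower semicontinuous, so $D$ is a smooth invariant subbundle of positive rank. The flows of members of $\mathcal A$ preserve $D$, so brackets of members of $\mathcal A$ are tangent to $D$. Thus $D$ is integrable, and $D=TM$ by primitivity.
\end{proof}

\subsection{Renormalisation at a sink}\label{sub:ren}

Conjugating by powers of a contraction is the standard way of producing flows \cite{Nakai,Rebelo,LR,Belliart}. The version below needs no condition on eigenvalues.

Let $(a,0)$ be a sink in $\R^q$. Choose a Euclidean norm, with closed balls $B(R)$ centred at $0$, and constants $\theta<1<\Lambda$ and $R_0\le1$, such that $\|Da\|\le\theta$ and $\|D(a^{-1})\|\le\Lambda$ on $B(2R_0)$. Let $R\le R_0$. For $u:B(R)\to\R^q$, we set
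$$\|u\|_r=\max_{i\le r}\sup_{B(R)}\|D^iu\|,\qquad |u|_d=\max_{i\le d}\|D^iu(0)\|.$$
If $\|u\|_0\le R_0$, we define $Tu$ on $B(R)$ by
$$\Id+Tu=a^{-1}\circ(\Id+u)\circ a.$$
Then $\|Tu\|_0\le\Lambda\|u\|_0$. Since $T0=0$, the chain rule gives, for $r\ge1$,
\begin{equation}\label{chain}
\|D^rTu\|_0\le\Lambda\theta^r\|D^ru\|_0+C_r\|u\|_{r-1}.
\end{equation}
Here $C_r$ depends on $a$, on $r$ and on an upper bound for $\|u\|_{r-1}$, but not on $R$. Only the restriction of $u$ to $B(\theta R)$ is used in these formulas.

\begin{prop}\label{ren}
Let $g_k$ be diffeomorphisms that converge to the identity on a neighbourhood of $0$ and are not flat at $0$. There are maps $f_j$ of the form $a^{-m}g_ka^m$ and positive numbers $\delta_j\to0$ such that $(f_j-\Id)/\delta_j$ converges, near $0$, to a vector field whose Taylor series at $0$ is not zero.
\end{prop}

\begin{proof}
Given $0<c<1$, let $d$ satisfy $\Lambda\theta^{d+1}\le c/4$. Taylor's formula gives
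\begin{equation}\label{taylor}
\|u\|_d\le3\left(|u|_d+R\|D^{d+1}u\|_0\right).
\end{equation}
For all small $R$, it follows from \eqref{chain} that
\begin{equation}\label{contract}
\|D^{d+1}Tu\|_0\le\tfrac c2\|D^{d+1}u\|_0+C|u|_d\quad\text{whenever }\|u\|_d\le R_0.
\end{equation}
We claim that there is $\e_0>0$, independent of $R$, with the following property.

\smallskip
$(*)$ \emph{Let $0<\e\le\e_0$. Assume that $\|u\|_{d+1}\le\e$, that $\|u\|_r\le A_r\e$ for all $r$, and that $|T^ju|_d\le\e c^j$ for all $j<m$. Then $T^mu$ is defined and $\|T^mu\|_r\le A'_r\e c^m$ for all $r$. The constants $A'_r$ depend on the sequence $(A_r)$, but not on $u$, $\e$ or $m$.}
\smallskip

Indeed, \eqref{contract} and \eqref{taylor} give, by induction on $j$, the bounds $\|D^{d+1}T^ju\|_0\le C'\e c^j$ for $j\le m$ and $\|T^ju\|_d\le C''\e c^j\le R_0$ for $j<m$. One application of \eqref{chain} bounds $\|T^mu\|_d$. For $r>d+1$ we have $\Lambda\theta^r\le c/2$, so \eqref{chain} turns a bound $O(\e c^j)$ on $\|T^ju\|_{r-1}$, $j\le m$, into a bound $O(\e c^j)$ on $\|T^ju\|_r$. This proves $(*)$.

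Write $g_k=\Id+u_k$. We first reduce to the case where there is $d_0$ such that $|u_k|_{d_0}\ne0$ for all $k$. If there is no such $d_0$, take $c=1/2$, a corresponding $d$, and one map $u=u_k$ with $|u|_{d+1}=0$. For small $R$ we have $\|u\|_{d+1}\le\e_0$, and $|T^ju|_d=0$ for all $j$. By $(*)$, $T^mu\to0$. The maps $T^mu$ all vanish to the same finite order at $0$, so we can use them instead of the $u_k$.

The operator $T$ induces a local diffeomorphism of the space of $d_0$-jets at $0$, fixing the zero jet. Hence there is $0<c<1/2$ such that $|Tu|_{d_0}\ge2c|u|_{d_0}$ when $|u|_{d_0}$ is small. Choose $d\ge d_0$ and $R$ for this $c$. Let $r_k\to\infty$ so slowly that $\e_k=\|u_k\|_{r_k}\to0$. For large $k$, there is a first integer $m_k$ such that
$$|T^{m_k}u_k|_d>\e_kc^{m_k}.$$
Otherwise we would have $(2c)^m|u_k|_{d_0}\le\e_kc^m$ for all $m$. Set $\delta_k=\e_kc^{m_k}$. By $(*)$, the maps $v_k=T^{m_k}u_k/\delta_k$ are bounded in every $C^r$ norm, and $|v_k|_d>1$. A convergent subsequence gives the result.
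\end{proof}

\begin{proof}[Proof of Theorem \ref{flows}]
Let $U$ be as in the definition of local non-discreteness. By minimality, a conjugate of the given sink has its fixed point in $U$. Proposition \ref{ren} and Lemma \ref{euler} give a non-zero adherent vector field, and Lemma \ref{span} applies.
\end{proof}

\section{Sinks and topological conjugacy}\label{sec:sinks}

In dimension one, Theorem \ref{sinks} follows from Sacksteder's argument \cite{Sack,DKN1}: among many disjoint images of an interval, one is short. We apply this idea to the neutral directions of a fixed point. Minimality provides the transversality that is needed.

\begin{proof}[Proof of Theorem \ref{sinks}]
We identify the two manifolds by $h$, so that $\G$ preserves two smooth structures on $M$. Let $(a,p)$ be a sink for the first one. The point $p$ is Lyapunov stable, so the derivative for the second structure has no eigenvalue of modulus greater than $1$. Let $k$ be the number of its eigenvalues of modulus $1$, counted with multiplicity. We choose $(a,p)$ with $k$ minimal, and assume that $k>0$. Unless otherwise stated, we work in a chart of the second structure centred at $p$.

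\smallskip
\emph{Step 1: cones.} Write $A=Da(0)$ and $\R^n=E^c\oplus E^s$, where $E^c$ corresponds to the eigenvalues of modulus $1$ and $E^s$ to the others. Choose Euclidean norms on these spaces and constants $0<\kappa<\kappa'$ such that $|Av|<\kappa|v|$ on $E^s\setminus\{0\}$ and $|Av|>\kappa'|v|$ on $E^c\setminus\{0\}$. Let
$$\mathcal C=\{v=v_c+v_s\ :\ |v_s|<|v_c|\}.$$
Let $\mathcal P$ be the closed unit ball of $\mathrm{Hom}(E^c,E^s)$, whose elements we identify with their graphs. Every linear map $L$ close enough to $A$ satisfies:
\begin{itemize}
\item[(a)] if $v\in\mathcal C$, then $Lv\in\mathcal C$ and $|(Lv)_c|\ge\kappa'|v_c|$;
\item[(b)] if $v\notin\mathcal C$, then $|(Lv)_s|\le\kappa|v_s|$;
\item[(c)] $L$ maps $\mathcal P$ into itself, with Lipschitz constant at most $\kappa/\kappa'$.
\end{itemize}
Choose a convex neighbourhood of $0$ on which all averages of $Da$ have these properties. Inside it, let $V$ be an open ball around $p$ in a chart of the \emph{first} structure, on which $a$ is a uniform contraction for that chart. Let $U\subset V$ be a smaller concentric closed ball.

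For $z\in V$, let $E(z)$ be the set of vectors $v$ such that $Da^j(z)v\notin\mathcal C$ for all $j\ge0$. By (b), these vectors satisfy $|Da^j(z)v|=O(\kappa^j)$. By (a), no other vector does. So $E(z)$ is a linear subspace. It meets $E^c$ trivially and contains any limit point of the subspaces $Da^j(z)^{-1}E^s$, so it is a complement of $E^c$. The condition $v\in E(z)$ is closed in $(z,v)$, so $E(z)$ is continuous in $z$. Let $\omega$ be the continuous $k$-form on $V$ obtained by pulling back a volume form of $E^c$ under the projection along $E(z)$.

\smallskip
\emph{Step 2: a transverse return.} For $x\in M$, let $W_x\subset\Lambda^kT^*_xM$ be spanned by the forms $(g^*\omega)_x$, where $g\in\G$ and $g(x)\in V\cap\mathcal C$. The dimension of $W_x$ is invariant and lower semicontinuous, hence constant. So $W$ is a continuous subbundle. The form $\omega$ is a section of $W$ over $V\cap\mathcal C$, and $0$ is in the closure of this set. Therefore $\omega_0\in W_0$.

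Since $\omega_0$ does not vanish on $E^c$, there is $b\in\G$ such that $b(0)\in V\cap\mathcal C$ and $(b^*\omega)_0$ does not vanish on $E^c$. This means that $Db(0)E^c$ meets $E(b(0))$ trivially. Replacing $b$ with $a^Nb$ for a large $N$, and using (a), we obtain
$$b(0)\in\mathcal C\cap\mathrm{int}\,U,\qquad Db(0)(E^c\setminus\{0\})\subset\mathcal C.$$
Let $f_0=a^m$ and $f_1=ba^m$. For large $m$, the following hold for $i=0,1$ and all $x,y\in U$:
\begin{itemize}
\item[(i)] $f_i$ maps $U$ into its interior, and is a uniform contraction in the chart of the first structure;
\item[(ii)] $f_1(x)-f_0(y)\in\mathcal C$;
\item[(iii)] if $x-y\in\mathcal C$, then $f_i(x)-f_i(y)\in\mathcal C$;
\item[(iv)] $Df_i(x)$ maps $\mathcal P$ into itself, with Lipschitz constant at most $1/2$.
\end{itemize}
The first two are clear. For the others, write $a^m(x)-a^m(y)=L_m\cdots L_1(x-y)$, where $L_j$ is an average of $Da$ on a segment. Then $L_j\to A$ uniformly in $x,y$, and $Da^m(x)$ is a product of the same kind. By (c), these products map $\mathcal P$ into arbitrarily small neighbourhoods of $E^c$, with Lipschitz constants tending to $0$. Every vector of $\mathcal C$ lies in a plane of $\mathcal P$, and $a^m(U)$ shrinks to $0$. So (iii) and (iv) follow from the property of $Db(0)$.

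\smallskip
\emph{Step 3: volume.} Let $\pi$ be the projection onto $E^c$ along $E^s$, and let $D\subset U\cap E^c$ be a $k$-dimensional disc. Let $w$ range over the $2^t$ compositions of $t$ maps $f_i$. By (ii) and (iii), the maps $\pi\circ w:D\to E^c$ are injective and have disjoint images in the bounded set $\pi(U)$. For $(x,P)\in U\times\mathcal P$, set
$$J_w(x,P)=\left|\det\left(\pi\circ Dw(x)\circ(\pi|_P)^{-1}\right)\right|.$$
By the change of variables formula, there are $w$ and $x\in D$ such that $J_w(x,E^c)\le C2^{-t}$.

The function $\log J_w$ is a sum of values of the continuous functions $\log J_{f_i}$ along an orbit in the compact set $U\times\mathcal P$. By (i) and (iv), the distance between two orbits after $s$ common letters tends to $0$ uniformly as $s\to\infty$. Hence $\log J_w$ varies by $o(t)$ on $U\times\mathcal P$. For large $t$, we get a composition $w$ with $J_w<1$ everywhere.

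By (i), $w$ has a fixed point $z$, which gives a sink for the first structure. Hence all eigenvalues of $Dw(z)$ have modulus at most $1$. By (iv), $Dw(z)$ fixes a plane $P\in\mathcal P$. Its action on $\mathcal P$ has, at $P$, the eigenvalues $\mu/\lambda$, where $\lambda$ is an eigenvalue on $P$ and $\mu$ is an eigenvalue on $\R^n/P$. So $|\mu|\le1/2$ for all such $\mu$. Finally, the determinant on $P$ has modulus $J_w(z,P)<1$. Thus $Dw(z)$ has fewer than $k$ eigenvalues of modulus $1$, a contradiction.
\end{proof}

\section{Counting Taylor series}\label{sec:count}

In this section and the next, $\G$ satisfies the hypotheses of Theorem \ref{main} and $(a,p)$ is any sink. We use a chart in which $p=0$, with a Euclidean norm and constants $\theta<1<\Lambda$ such that $\|Da\|\le\theta$ and $\|(Da)^{-1}\|\le\Lambda$ near $0$.

By Theorem \ref{flows}, there are adherent vector fields $X_1,\dots,X_n$ that are independent at $0$. For $x$ near $0$, the inverse function theorem gives a map
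$$\psi_x=\p_{X_1}^{t_1(x)}\circ\cdots\circ\p_{X_n}^{t_n(x)},\qquad\psi_x(0)=x,$$
which depends smoothly on $x$ and is a limit near $0$. We fix a closed ball $B$ centred at $0$, so small that all of this holds on $2B$.

A \textbf{system} is a finite set $F$ of pairs $(f,Q)$, where $f\in\G$ and $Q\subset B$ is a compact subset of its domain, such that $f(Q)\subset B$ and
$$\|Df(x)\|\le2\Lambda,\quad\|Df(x)^{-1}\|\le2\Lambda\qquad\text{for all }x\in Q.$$
A \textbf{chain} of length $t$ consists of pairs $(f_s,Q_s)\in F$, $1\le s\le t$, and points $x_0,\dots,x_t$ such that $x_{s-1}\in Q_s$ and $x_s=f_s(x_{s-1})$. If $x_0=0$, we call $w=f_t\circ\cdots\circ f_1$ a \textbf{word}. Let $N_F(t)$ be the number of distinct Taylor series at $0$, constant terms included, of words of length $t$. The point of the next statement is that the bound $2\Lambda$ does not depend on $m$.

\begin{prop}\label{growth}
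For every integer $m\ge1$, there is a system $F$ such that $N_F(t)\ge m^t$ for all large $t$.
\end{prop}

Let $\hat\g_x$ be the space of Taylor series at $x$ of elements of $\g_x$. Its dimension, possibly infinite, is invariant and lower semicontinuous, hence constant. We distinguish two cases.

\subsection{The infinite dimensional case}

If $\hat\g_0$ has infinite dimension, there are arbitrarily large $k\ge2$ for which some $X\in\g_0$ vanishes at $0$ to order exactly $k$. Let $Y\ne0$ be its homogeneous part of degree $k$. The $k$-jet of $\p_X^s$ at $0$ is $\xi_s=\Id+sY$.

Consider the manifold of $k$-jets at $0$ of local diffeomorphisms with target in the interior of $B$. Let $J$ be the closure, in this manifold, of the set of jets of elements of $\G$.

We first note that for every $\zeta\in J$, there are elements $f\in\G$ such that $f\circ\zeta$ is arbitrarily close to the identity jet. Indeed, let $g_i\in\G$ have jets tending to $\zeta$, and let $x_i=g_i(0)$ and $x=\zeta(0)$. The germ $\chi_i=g_i^{-1}\psi_{x_i}\psi_x^{-1}$ at $x$ belongs to $\overline\G$. The jet
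$$\chi_i\circ\zeta=(\psi_{x_i}^{-1}g_i)^{-1}\circ(\psi_x^{-1}\zeta)$$
tends to the identity in the Lie group of $k$-jets fixing $0$. It remains to approximate $\chi_i$ by an element of $\G$.

Let $\Omega=\{\xi\in J:|\xi-\Id|_k\le\eta\}$. For small $\eta>0$, this set is compact, and every $\zeta\in a\Omega a^{-1}$ belongs to $J$ and satisfies $\|D\zeta(0)^{\pm1}\|<2$. For such a $\zeta$, the previous remark gives $f\in\G$ and a compact neighbourhood $L$ of $\zeta(0)$ with the following properties. We have $f(L)\subset B$ and $\|Df(y)^{\pm1}\|\le2$ for $y\in L$. Moreover, every $\zeta'\in J$ close to $\zeta$ has its target in $L$ and satisfies $f\circ\zeta'\in\Omega$.

By compactness, finitely many $(f,L)$ suffice for all of $a\Omega a^{-1}$. The corresponding pairs $(f\circ a,\,B\cap a^{-1}(L))$ form a system $F$. For each $\xi\in\Omega$, there is $(g,Q)\in F$ such that $\xi(0)\in Q$ and $g\circ\xi\circ a^{-1}\in\Omega$.

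Choose $s_0>0$ such that $\xi_s\in\Omega$ for $0\le s\le s_0$. Since $\xi_s(0)=0$, iteration gives, for each such $s$, a word $w_s$ of length $t$ such that
$$\zeta_s=w_s\circ\xi_s\circ a^{-t}\in\Omega.$$
Suppose that $w_s$ and $w_{s'}$ have the same $k$-jet at $0$. With $A=Da(0)$, we get
$$\zeta_{s'}^{-1}\circ\zeta_s=a^t\circ\xi_{s-s'}\circ a^{-t}=\Id+(s-s')\,A^t\circ Y\circ A^{-t}.$$
The left side is bounded independently of $t$, whereas
$$\|Y\|\le(\Lambda\theta^k)^t\,\|A^t\circ Y\circ A^{-t}\|.$$
Therefore $|s-s'|\le C(\Lambda\theta^k)^t$, and $N_F(t)\ge c(\Lambda\theta^k)^{-t}$ for some $c>0$. Choosing $k$ with $\Lambda\theta^k<1/m$ proves Proposition \ref{growth} in this case.

\subsection{The finite dimensional case}

Let $Y_1,\dots,Y_q$ be adherent vector fields whose Taylor series form a basis of $\hat\g_0$. For some $l$, their $l$-jets are independent at every point of an open ball $U\subset B$ centred at $0$. Their Taylor series then form a basis of $\hat\g_x$ for every $x\in U$. Let $\g$ be their linear span.

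\begin{lemma}\label{lie}
Every adherent vector field on a connected open subset of $U$ is the restriction of a unique element of $\g$. The space $\g$ is a Lie algebra, and it is not solvable.
\end{lemma}

\begin{proof}
If $Y$ is adherent, there are unique functions $c_i$ such that $\partial^\beta Y=\sum c_i\,\partial^\beta Y_i$ for all multi-indices $\beta$. They are smooth because the $l$-jets are independent. Differentiating, we find $\sum(\partial_jc_i)\,\partial^\beta Y_i=0$ for all $j$ and $\beta$, so the $c_i$ are constant. In particular $(\p_X^t)_*Y\in\g$ locally, for $X,Y\in\g$ and small $t$. Hence $[X,Y]\in\g$.

Suppose that $\g$ is solvable. By minimality every $\g_x$ is isomorphic to $\g$. Let $\mathfrak a_x$ be the last non-zero term of its derived series. These abelian algebras define a family of local vector fields that is invariant under $\overline\G$. By Lemma \ref{span}, it spans every tangent space. Near any point, $n$ independent members of this family are the coordinate vector fields of a chart. The other members commute with them, so they are constant in this chart. They are therefore the parallel vector fields of a flat torsion free connection preserved by $\G$. This is excluded, since $\G$ is not affine.
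\end{proof}

By this lemma, a germ $g\in\overline\G$ with source and target in $U$ induces an automorphism $\Ad(g)\in\GL(\g)$. It is a continuous function of the $(l+1)$-jet of $g$, is locally constant along a given map, and respects composition. Moreover $\Ad(\p_X^t)=e^{-t\,\ad X}$.

We use two results on linear groups. By Tits \cite{Tits}, a subgroup of $\GL(q,\R)$ is virtually solvable or contains a free group of rank two. The uniform version is due to Breuillard \cite[Theorem 1.1]{Br}.

\begin{theo}[Breuillard]\label{breuillard}
For every $q$ there is $N(q)$ with the following property. If $\Sigma\subset\GL(q,\R)$ is finite, symmetric, contains the identity and generates a group that is not virtually solvable, then $\Sigma^{N(q)}$ contains two elements that freely generate a free group.
\end{theo}

Fix $R$ such that $B(3R)\subset U$ and the maps $\p_{Y_i}^t$ are limits near $B(3R)$ for small $|t|$. For small $\e>0$, let $\Sigma_\e$ be the set of $g\in\G$ such that $g$ and $g^{-1}$ are defined on $B(2R)$ and are $\e$-close to the identity there in the $C^1$ norm. The closure of the group generated by $\Ad(\Sigma_\e)$ contains all $e^{t\,\ad Y_i}$. So it contains the connected group with Lie algebra $\ad\,\g$, which is not solvable. Hence $\Ad(\Sigma_\e)$ generates a group that is not virtually solvable. By the theorem of Tits, so does one of its finite subsets.

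Theorem \ref{breuillard} now gives products $u,v$ of at most $N(q)$ elements of $\Sigma_\e$ such that $\Ad(u)$ and $\Ad(v)$ freely generate a free group. Set $g_i=u^ivu^{-i}$ for $0\le i\le m$. The set $S=\{\Ad(g_0),\dots,\Ad(g_m)\}$ is a basis of a free group. Each $g_i$ is a product of at most $(2m+1)N(q)$ elements of $\Sigma_\e$, and this number does not depend on $\e$. For small $\e$, the maps $g_i\circ a$ therefore send $B(R)$ into itself, and the pairs $(g_i\circ a,B(R))$ form a system $F$ in which every composition is a word.

For any finite set $E\subset\GL(\g)$, we have $|SE|\ge m|E|$. To see this, form the bipartite graph on $E\sqcup SE$ joining $x\in E$ to $sx$ for each $s\in S$. A cycle would give a non-trivial reduced relation among the elements of $S$. So the graph is a forest, and $(m+1)|E|\le|E|+|SE|$.

Let $E_t$ be the set of all $\Ad(w)$, where $w$ is a word of length $t$. Then $E_{t+1}=S\,\Ad(a)E_t$, so $|E_t|\ge m^t$. As $\Ad(w)$ is determined by the Taylor series of $w$ at $0$, we get $N_F(t)\ge m^t$. This completes the proof of Proposition \ref{growth}. \qed

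\section{Close returns for both actions}\label{sec:returns}

Let $h:M\to M'$ be a homeomorphism such that $g'=hgh^{-1}$ is smooth for all $g\in\G$. From now on a prime on a map denotes this conjugate. We take a chart of $M'$ in which $h(0)=0$, and we choose $B$ so small that $h(2B)$ lies in it.

\subsection{Growth of derivatives}

We have no control on the derivatives of the maps $f'$ for $(f,Q)$ in a system. However, we can control their growth rate along chains.

\begin{lemma}\label{holder}
There are $C>0$ and $0<\alpha\le1$ such that $|x-y|\le C|h(x)-h(y)|^\alpha$ for all $x,y\in2B$.
\end{lemma}

\begin{proof}
Let $x\in2B$. For large $N$, the germ $a^{-N}\psi_x^{-1}\in\overline\G$ sends $x$ to $0$ and expands all vectors by more than $2$. So there are $g\in\G$ and a neighbourhood $U_x$ of $x$ such that $g$ maps $U_x$ into $B$ and at least doubles distances on $U_x$, and such that $g'$ is Lipschitz on $h(U_x)$. Cover $2B$ by finitely many $U_x$. Let $\delta$ be a Lebesgue number of the cover, and let $L\ge2$ be a common Lipschitz constant of the maps $g'$.

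If $0<|x-y|<\delta$, then $j\le1+\log_2(\delta/|x-y|)$ of these maps, applied in turn, send $x$ and $y$ to points of $B$ at distance at least $\delta$. The images of such points under $h$ are at distance at least some $c>0$. Hence $c\le L^j|h(x)-h(y)|$, which gives the lemma with $\alpha=1/\log_2L$.
\end{proof}

\begin{prop}\label{exponent}
There is $K\ge1$ with the following property. For every system $F$, there is $C_F$ such that all words $w$ of length $t$ satisfy
$$\|Dw(0)^{\pm1}\|\le C_Fe^{Kt},\qquad\|Dw'(0)^{\pm1}\|\le C_Fe^{Kt}.$$
\end{prop}

\begin{proof}
We take $K=1+\frac4{3\alpha}\log(3\Lambda)$. The first bound is clear. For the second, we adapt the classical proof that linear instability implies instability \cite[Section 5.1]{Henry}.

Add to $F$ the pairs $(f^{-1},f(Q))$, so that chains can be reversed. For a chain, write $L_s=Df'_s(h(x_{s-1}))$. Let $M_t$ be the supremum of $\|L_t\cdots L_1\|$ over all chains of length $t$. This sequence is submultiplicative. Let
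$$\lambda=\lim\tfrac1t\log M_t=\inf\tfrac1t\log M_t.$$
It is enough to show that $\lambda\le K-1$. We may assume that $\lambda>0$, and we set $\mu=3\lambda/4$. Then $e^{\lambda t}\le M_t\le Ce^{5\lambda t/4}$. Constants in this proof depend on $F$.

Take a chain of length $t$ and a vector $v_0\ne0$ such that the vectors $v_s=L_s\cdots L_1v_0$ satisfy $|v_t|\ge\frac12e^{\lambda t}|v_0|$. Let $S\le t$ maximise $e^{-\mu s}|v_s|$. Then $S\to\infty$ as $t\to\infty$. Fix a small $\delta>0$, and rescale $v_0$ so that $|v_S|=\delta$. We have
$$|v_s|\le\delta e^{\mu(s-S)}\qquad(0\le s\le S).$$
Consider the orbit $y_0=h(x_0)+v_0$, $y_s=f'_s(y_{s-1})$, and write $y_s=h(x_s)+z_s$. As long as $z_{s-1}$ is small, $z_s=L_sz_{s-1}+O(|z_{s-1}|^2)$. If $|z_j|\le2\delta e^{\mu(j-S)}$ for all $j<s$, then
$$|z_s-v_s|\le C\sum_{j<s}e^{5\lambda(s-j)/4}\,\delta^2e^{2\mu(j-S)}\le C'\delta^2e^{2\mu(s-S)},$$
because $2\mu>5\lambda/4$. Take $\delta$ with $C'\delta\le1/2$. By induction, $|z_s|\le2\delta e^{\mu(s-S)}$ for all $s\le S$, and $|z_S|\ge\delta/2$.

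If $\delta$ is small enough, the points $h^{-1}(y_s)$ lie in $2B$ and are so close to $x_s$ that each map of the chain multiplies their distance by at most $3\Lambda$. At time $S$ this distance is at least some $c(\delta)>0$, by uniform continuity of $h$. Lemma \ref{holder} bounds it at time $0$. We obtain
$$c(\delta)\le C\,(3\Lambda)^S\left(\delta e^{-\mu S}\right)^\alpha.$$
Letting $S\to\infty$ gives $\alpha\mu\le\log(3\Lambda)$, that is $\lambda\le K-1$.
\end{proof}

\subsection{The pigeonhole principle}

For $g\in\G$, let $\hat g(x,y)=(g(x),g'(y))$. We read these maps in the product chart $\R^{2n}$, with any fixed Euclidean norm. Quotients $w_2^{-1}w_1$ of nearby elements are a familiar source of maps close to the identity in dimension one (see \cite{DKN2}). Here there are so many words that we can match high order jets of both actions.

\begin{prop}\label{returns}
Let $r,N\ge1$. There are arbitrarily small $\sigma>0$ for which one can find $g\in\G$, not flat at $0$, such that $\hat g$ is defined on $B(\sigma)\subset\R^{2n}$ and
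$$\|\hat g-\Id\|_{C^r(B(\sigma))}\le\sigma^N.$$
\end{prop}

\begin{proof}
Set $d=2N+2r$ and $H=5K+4K(d+1)$. Let $q$ be the dimension of the space of triples formed by a point of $\R^{2n}$, a square matrix of size $2n$ and a $d$-jet at $0$ of a self-map of $\R^{2n}$. Choose $m>e^{q(H+K)}$, and then a system $F$ given by Proposition \ref{growth}. This is possible because $K$ does not depend on $F$. We now let $t\to\infty$. Implicit constants may depend on $F$ and on the order of differentiation, but not on $t$ or on the word.

Let $\rho=e^{-4Kt}$. For a word $w=f_t\circ\cdots\circ f_1$, set
$$\hat x_s=(x_s,h(x_s)),\qquad D_s=D(\hat f_s\circ\cdots\circ\hat f_1)(0),\qquad\tau_s(z)=\hat x_s+\rho D_sz.$$
In particular $\tau_0(z)=\rho z$. By Proposition \ref{exponent}, $\|D_s^{\pm1}\|=O(e^{Kt})$. The map $\tau_s^{-1}\hat f_s\tau_{s-1}$ is defined on $B(4)$ for large $t$, fixes $0$ and has derivative $\Id$ there. Its derivative of order $j\ge2$ is
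$$O\left(\rho^{j-1}e^{(j+1)Kt}\right)=O(e^{-Kt}).$$
So it is $O(e^{-Kt})$-close to the identity in every $C^j$ norm. The composition $\tilde w=\tau_t^{-1}\hat w\tau_0$ of these $t$ maps is thus defined on $B(3)$, and is $O(te^{-Kt})$-close to the identity in every $C^j$ norm.

Attach to $w$ the triple $(\hat x_t,D_t,j^d_0\tilde w)\in\R^q$, whose norm is $O(e^{Kt})$. These triples lie in $O(e^{q(H+K)t})$ cubes of side $e^{-Ht}$. For large $t$, this is less than $m^t$. So two words $w_1,w_2$ with different Taylor series at $0$ have their triples in the same cube.

Let $g=w_2^{-1}w_1$ and $\tilde g=\tau_0^{-1}\hat g\tau_0$. Then
$$\tilde g=\tilde w_2^{-1}\circ\beta\circ\tilde w_1,$$
where $\beta$ is the map $\tau_t$ of $w_1$ followed by the inverse of the map $\tau_t$ of $w_2$. This affine map satisfies
$$\beta-\Id=O\left(\rho^{-1}e^{Kt}e^{-Ht}\right)=O(\rho^{d+1}).$$
Hence $\tilde g$ is defined on $B(1)$, is bounded there in the $C^{d+1}$ norm, and satisfies $|\tilde g-\Id|_d=O(\rho^{d+1})$. By Taylor's formula, $D^j(\tilde g-\Id)=O(\rho^{d+1-j})$ on $B(\rho)$ for $j\le r$. Rescaling, we find
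$$D^j(\hat g-\Id)=O(\rho^{d+2-2j})=O(\rho^{2N+2})\quad\text{on }B(\rho^2).$$
This is the required bound, with $\sigma=\rho^2$ and $t$ large. Finally $g$ is not flat at $0$, since $w_1=w_2\circ g$ and $w_2$ have different Taylor series.
\end{proof}

\section{Rigidity results}\label{sec:rigid}

\subsection{Pseudogroups}

We can now prove the main result.

\medskip
\noindent\textbf{Theorem \ref{main}.} \emph{Let $\G$ be a minimal, primitive and locally non-discrete pseudogroup with a sink. If $\G$ is not affine, then it is rigid.}

\begin{proof}
Let $h$ be a homeomorphism such that all maps $g'=hgh^{-1}$ are smooth. Choose the sink $(a,p)$ given by Theorem \ref{sinks}, and use it in Sections \ref{sec:count} and \ref{sec:returns}. Then $(\hat a,0)$ is a sink in $\R^{2n}$. Let the norm, $\theta$, $R_0$ and $T$ now be those attached to $\hat a$ in Subsection \ref{sub:ren}.

Fix $r\ge1$. By \eqref{chain}, there is $C\ge1$ such that for all $R\le R_0$,
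$$\|Tu\|_{C^r(B(R))}\le C\|u\|_{C^r(B(\theta R))}$$
whenever the norm on the right is at most $R_0$. Let $N_0=\log C/\log(1/\theta)$, and apply Proposition \ref{returns} with $N>N_0$. If $m$ is the least integer such that $\theta^mR_0\le\sigma$, then $C^m=O(\sigma^{-N_0})$. Applying the inequality $m$ times, we get
$$\|\hat a^{-m}\hat g\hat a^m-\Id\|_{C^r(B(R_0))}=O(\sigma^{N-N_0}).$$
This is as small as we wish. Letting $r\to\infty$, we obtain $g_r\in\G$ such that the maps $\hat g_r$ converge to the identity on $B(R_0)$ and are not flat at $0$.

By Proposition \ref{ren}, there are $f_j\in\G$ and $\delta_j\to0$ such that $(\hat f_j-\Id)/\delta_j$ converges near $0$ to a vector field with non-zero germ. Since the $\hat f_j$ are product maps, this field has the form $(X(x),X'(y))$. We have $h\circ f_j^k=(f'_j)^k\circ h$, so Lemma \ref{euler} gives
\begin{equation}\label{match}
h\circ\p_X^t=\p_{X'}^t\circ h
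\end{equation}
near $0$, for small $|t|$. If $X$ vanished near $0$, then so would $X'$. Hence $X$ is not zero.

Call a local vector field $X$ on $M$ \emph{matched} if \eqref{match} holds locally for some smooth vector field $X'$. The family of matched vector fields is invariant under $\G$ and under the local flows of its members. By Lemma \ref{span}, at every point $x$ there are $n$ independent matched vector fields $X_1,\dots,X_n$. Then
$$h\left(\p_{X_1}^{t_1}\circ\cdots\circ\p_{X_n}^{t_n}(x)\right)=\p_{X'_1}^{t_1}\circ\cdots\circ\p_{X'_n}^{t_n}(h(x)).$$
The numbers $t_1,\dots,t_n$ are smooth coordinates near $x$, so $h$ is smooth. The rank of $Dh$ is invariant and lower semicontinuous, hence constant. As $h$ is injective, this rank is $n=\dim M'$, and $h$ is a diffeomorphism.
\end{proof}

\subsection{Closed manifolds}

\begin{proof}[Proof of Theorem \ref{closed}]
We only have to show that $\Gamma$ is not affine. Suppose that it preserves a flat torsion free connection, and let $(a,p)$ be a sink. The exponential map at $p$ is affine and locally conjugates $Da(p)$ to $a$. Using this relation, it extends to an affine diffeomorphism from $T_pM$ onto the basin $\mathcal B$ of $p$. In particular, a geodesic that meets $\mathcal B$ stays in $\mathcal B$.

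Since $M$ is compact and connected, the open set $\mathcal B\simeq\R^n$ has a boundary point $z$. In a convex affine chart around $z$, a segment joins a point of $\mathcal B$ to $z$. Hence $z\in\mathcal B$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dense}]
In each case $G$ is transitive. It has a sink, given respectively by a cut-off linear contraction, a cut-off contact dilation in a Darboux chart, and a suitable element of a maximal split torus of $P$.

It is also primitive. For $\Diff_0(M)$, the stabiliser of a point acts irreducibly on the tangent space. In the contact case, the only non-trivial invariant subspace is the contact hyperplane, and the contact distribution is not integrable. On $G/P$, an invariant foliation would give a subalgebra strictly between the Lie algebras of $P$ and $G$, and there is none.

Let $\Gamma$ be a group whose closure contains $G$. It is minimal because $G$ is transitive. It has a sink because sinks persist under $C^1$ perturbations. It is primitive because an invariant foliation is also invariant under the closure. Finally, $G$ contains a flow $\p^t$ whose generator does not vanish on some small closed ball. For large $k$, sufficiently good approximations of $\p^{1/k}$ in $\Gamma$ have no fixed point in this ball, and they tend to the identity. So $\Gamma$ is locally non-discrete, and Theorem \ref{closed} applies.
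\end{proof}

\subsection{Analytic conjugacy}

\begin{prop}\label{analytic}
In Theorem \ref{main}, assume that the two manifolds and the two pseudogroups are real analytic. Then the conjugacy $h$ is real analytic.
\end{prop}

\begin{proof}
We use the classical fixed point argument at a sink $(a,0)$. In analytic charts, choose $\theta<1$ and $\Lambda$ such that $\|Da\|\le\theta$ and $\|D(a'^{-1})\|\le\Lambda$ near $0$ in $\mathbb C^n$. Let $P$ be the Taylor polynomial of $h$ of a degree $d$ such that $\Lambda\theta^{d+1}<1$. Then $a'^{-1}Pa(z)-P(z)=O(|z|^{d+1})$.

Take $C$ large, then a small ball, and consider the maps $u$ on this ball such that $|u(z)-P(z)|\le C|z|^{d+1}$. The operator $u\mapsto a'^{-1}ua$ preserves this set and contracts the distance $\sup|u(z)-v(z)|/|z|^{d+1}$. This holds both for holomorphic maps on the complex ball and for continuous $\mathbb C^n$-valued maps on the real ball. The fixed point in the second space is $h$, so $h$ is the restriction of the holomorphic fixed point. The set where $h$ is analytic is thus a non-empty invariant open set, and it is equal to $M$.
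\end{proof}

\section{Non-rigid examples}\label{sec:examples}

The following classical examples show the role of the hypotheses.

\subsection{An affine example}

The group generated by $x\mapsto x+1$ and $x\mapsto2x$ acts minimally on $\R$, has a sink and is locally non-discrete. For small $\e\ne0$, the map $f(x)=2x+\e\sin2\pi x$ lifts an expanding circle map of degree $2$. So there is a homeomorphism $h$ with $h(0)=0$, $h(x+1)=h(x)+1$ and $h(2x)=f(h(x))$. It conjugates the group to a group of analytic diffeomorphisms. It is not a diffeomorphism, because $Df(0)\ne2$. Affine pseudogroups must therefore be excluded from Theorem \ref{main}, and flows in the closure of one action do not by themselves imply rigidity.

\subsection{Examples on closed manifolds}

Two distinct points of the Teichm\"uller space of a closed surface give topologically conjugate circle actions with different multipliers. These actions satisfy all hypotheses of Theorem \ref{closed} except local non-discreteness. The product of such a group with a dense subgroup of $\PSL(2,\R)$, acting on the torus, satisfies all hypotheses except primitivity, and is not rigid either. Finally, an irrational rotation satisfies all hypotheses except the existence of a sink, and Arnold \cite{Arnold} showed that some irrational rotations are not rigid.

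\end{document}
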